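\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repupper}{Theorem \ref{upper}}
\newtheorem*{repsharp}{Theorem \ref{sharp}}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}

\begin{document}

\title{The sharp Kojima--McShane inequality for free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

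\noindent\textbf{Abstract:} Let $G_\phi$ be the mapping torus of an outer automorphism $\phi$ of a free group of rank $n$. We bound the $\ell^2$-torsion of $G_\phi$ in terms of $n$ and the stretch factors of $\phi$ and $\phi^{-1}$, and show that the bound is optimal for every $n\geq3$. In particular, the volume--entropy inequality of Kojima and McShane holds for all free-by-cyclic groups with its original constant, and in this generality that constant is the best possible.

\section{Introduction}

Let $f$ be a pseudo-Anosov homeomorphism of an orientable surface $\Sigma$ of finite type, with stretch factor $\lambda(f)$. Its mapping torus $M_f$ is hyperbolic, and Brock \cite{Br} showed that the volume of $M_f$ is comparable to the translation length of $f$ on the pants graph. It follows that the volume is at most a multiple of $\log\lambda(f)$. Kojima and McShane made the multiple explicit by means of renormalized volume; see also \cite{BB}.

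\begin{theorem}[Kojima--McShane, \cite{KM}]\label{KM}
For every pseudo-Anosov homeomorphism $f$ of $\Sigma$,
$$\Vol(M_f)\leq 3\pi\,|\chi(\Sigma)|\log\lambda(f).$$
\end{theorem}

Both sides of this inequality make sense for an outer automorphism $\phi$ of the free group $F_n$, $n\geq2$. The stretch factor $\lambda(\phi)$ is the largest exponential growth rate of a conjugacy class. The volume is replaced by
$$\tau(\phi)=-\rho^{(2)}(G_\phi),$$
where $G_\phi=F_n\rtimes_\phi\Z$ and $\rho^{(2)}$ is the $\ell^2$-torsion. Indeed, if $\phi$ is induced by a pseudo-Anosov homeomorphism $f$ of a punctured surface, then $\tau(\phi)=\Vol(M_f)/6\pi$ by L\"uck and Schick \cite{LS}. For such $\phi$, Theorem \ref{KM} reads
\begin{equation}\label{KMfree}
\tau(\phi)\leq\tfrac12(n-1)\log\lambda(\phi).
\end{equation}
Most outer automorphisms do not come from surfaces, so renormalized volume is not available for them. Clay bounded $\tau(\phi)$ in terms of the strata of a relative train track map, and deduced:

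\begin{theorem}[Clay, \cite{Cl1}]\label{clay}
If $\phi\in\Out(F_n)$ has an irreducible train track representative, then
$$\tau(\phi)\leq3(n-1)\log\lambda(\phi).$$
\end{theorem}

Lower bounds for $\tau(\phi)$ were later studied in \cite{Cl2}, but we know of no improvement of this upper bound. Its constant is six times the one in \eqref{KMfree}. This leaves open whether \eqref{KMfree} holds for all free-by-cyclic groups, and what the best constant is.

We settle both points. In contrast with the surface case, $\lambda(\phi)$ and $\lambda(\phi^{-1})$ may be different \cite{HM}, and the sharp inequality involves both of them. Our main result is:

\begin{theorem}\label{upper}
For every $n\geq2$ and every $\phi\in\Out(F_n)$,
$$\tau(\phi)\leq\frac{n-1}{2}\cdot\frac{\log\lambda(\phi)\,\log\lambda(\phi^{-1})}{\log\lambda(\phi)+\log\lambda(\phi^{-1})},$$
where the last fraction is read as $0$ if its denominator vanishes.
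\end{theorem}

As in \cite{Cl1}, we express $\tau(\phi)$ through the Fox Jacobian and pass to high powers of $\phi$. Clay estimates the operator norm of the Jacobian by word lengths. We use its Hilbert--Schmidt norm, which is only the square root of a sum of word lengths. We also restrict the Jacobian to the $\ell^2$-cycles of the fibre. This space has dimension $n-1$, and the expanded and contracted directions have to share it.

Nothing is lost in these steps, even for automorphisms whose mapping tori are hyperbolic groups:

\begin{theorem}\label{sharp}
Let $p,q\geq1$ and $n=p+q+1$. There are $\phi_k\in\Out(F_n)$, with irreducible train track representatives, such that as $k\to\infty$
$$\tau(\phi_k)\sim\frac{k\log2}{2},\qquad \log\lambda(\phi_k)\sim\frac{k\log2}{p},\qquad\log\lambda(\phi_k^{-1})\sim\frac{k\log2}{q}.$$
In particular, the ratio of the two sides in Theorem \ref{upper} tends to $1$. If $q=1$, then $\phi_k$ is fully irreducible and $G_{\phi_k}$ is word-hyperbolic.
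\end{theorem}

Together, the two theorems give:

\begin{corollary}\label{best}
For every $n\geq2$ and every $\phi\in\Out(F_n)$,
$$\tau(\phi)\leq\tfrac12(n-1)\log\lambda(\phi)\qquad\text{and}\qquad\tau(\phi)\leq\tfrac18(n-1)\log\big(\lambda(\phi)\lambda(\phi^{-1})\big).$$
Neither $\frac12$ nor $\frac18$ can be replaced by a smaller constant independent of $n$, even if $\phi$ is required to be fully irreducible with $G_\phi$ word-hyperbolic.
\end{corollary}

A pseudo-Anosov homeomorphism and its inverse have the same stretch factor. So for punctured surfaces the second inequality gives an algebraic proof of Theorem \ref{KM} with $3\pi/2$ in place of $3\pi$. We do not claim that this is optimal for $3$-manifolds.

The examples also show that Brock's upper bound fails if the pants graph is replaced by the free splitting graph:

\begin{corollary}\label{brock}
For every $n\geq3$, the function $\tau$ is unbounded on the set of fully irreducible $\phi\in\Out(F_n)$ for which $G_\phi$ is word-hyperbolic and which have translation length at most $1$ on the free splitting graph.
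\end{corollary}

\noindent\textbf{Outline:} Section 2 collects what we need about determinants and $\ell^2$-torsion. Theorem \ref{upper} is proved in Section 3. In Section 4 we construct the examples, and prove Theorem \ref{sharp} and the two corollaries.

\section{Determinants and $\ell^2$-torsion}

A general reference for this section is \cite{Lu}. Let $G$ be a countable group. Matrices over $\C G$ act on row vectors in $\ell^2(G)^r$ by right multiplication. By a \emph{Hilbert module} we mean a closed subspace of some $\ell^2(G)^r$ that is invariant under the left action of $G$. All operators are bounded and $G$-equivariant, and $\tr$ and $\dim$ are the von Neumann trace and dimension.

\begin{definition}
Let $A$ be an operator on a Hilbert module $V$. Let $\nu_A$ be the trace of the spectral measure of $(A^*A)^{1/2}$; it is a measure on $[0,\infty)$ of mass $\dim V$. The \emph{Fuglede--Kadison determinant} \cite{FK} and the \emph{Hilbert--Schmidt norm} of $A$ are given by
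$$\Delta(A)=\exp\int\log s\,d\nu_A(s),\qquad\|A\|_2^2=\tr(A^*A)=\int s^2\,d\nu_A(s).$$
\end{definition}

For a matrix over $\C G$, the number $\|A\|_2^2$ is the sum of the squared absolute values of all coefficients of all entries. It does not increase when $A$ is restricted to an invariant submodule. We write $\Delta_G$ when the group matters, and we use the following standard properties.

\begin{enumerate}
\item[(D1)] $\Delta$ is multiplicative, equals $1$ on unitary operators, and is invariant under conjugation by isomorphisms of Hilbert modules.
\item[(D2)] If $W\subset V$ is an $A$-invariant submodule, then $\Delta(A)$ is the product of the determinants of the operators induced on $W$ and on $V/W$.
\item[(D3)] If $A^*A\leq B^*B$, then $\Delta(A)\leq\Delta(B)$.
\item[(D4)] If $H\leq G$ and $A$ is a matrix over $\C H$, then $\Delta_G(A)=\Delta_H(A)$. In particular $\Delta(1-g)=1$ if $g$ has infinite order. If $[G:H]=d<\infty$, then $\Delta_H(A)=\Delta_G(A)^d$ for every $G$-equivariant $A$.
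\item[(D5)] If $A(\zeta)$ is a polynomial in $\zeta\in\C$ with operator coefficients, then $\log\Delta(A(\zeta))$ is subharmonic or identically $-\infty$ (Brown \cite{Bro}).
\end{enumerate}

Fix a basis $x_1,\dots,x_n$ of $F_n$. We denote by $|g|$ the word length of $g\in F_n$, and by $\|g\|$ the least word length of a conjugate of $g$.

\begin{definition}
The \emph{stretch factor} of $\phi\in\Out(F_n)$ is
$$\lambda(\phi)=\sup_{g\neq1}\ \limsup_{k\to\infty}\|\phi^k(g)\|^{1/k}.$$
\end{definition}

Let $\Phi\in\Aut(F_n)$ represent $\phi$, so that
$$G_\phi=\langle F_n,t\mid t^{-1}gt=\Phi(g)\text{ for }g\in F_n\rangle.$$
The \emph{Jacobian} of $\Phi$ is the matrix of Fox derivatives $J(\Phi)=(\partial\Phi(x_i)/\partial x_j)_{i,j}$. Let $d$ be the column vector with entries $x_i-1$. The chain rule and the fundamental formula of the Fox calculus \cite{Fox} are
\begin{equation}\label{fox}
J(\Psi\circ\Phi)=\Psi(J(\Phi))\,J(\Psi),\qquad J(\Phi)\,d=\Phi(d).
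\end{equation}
The next result is all that we use about $\ell^2$-torsion.

\begin{theorem}[{L\"uck, \cite[Theorems 1.39, 7.27 and 7.29]{Lu}; see also \cite{Cl1}}]\label{luck}
The operator $I-tJ(\Phi)$ on $\ell^2(G_\phi)^n$ is injective, and
$$\tau(\phi)=\log\Delta\big(I-tJ(\Phi)\big).$$
Moreover, $\tau(\phi^k)=k\,\tau(\phi)$ for all $k\geq1$.
\end{theorem}

\section{Upper bound for the torsion}

In this section we prove:

\begin{repupper}
For every $n\geq2$ and every $\phi\in\Out(F_n)$,
$$\tau(\phi)\leq\frac{n-1}{2}\cdot\frac{\log\lambda(\phi)\,\log\lambda(\phi^{-1})}{\log\lambda(\phi)+\log\lambda(\phi^{-1})}.$$
\end{repupper}

Write $G=G_\phi$ and $T=tJ(\Phi)$. By \eqref{fox},
\begin{equation}\label{Tinv}
T^{-1}=t^{-1}J(\Phi^{-1}),\qquad Td=dt.
\end{equation}
We first replace $\ell^2(G)^n$ by a smaller module.

\begin{definition}
The module of \emph{$\ell^2$-cycles} is $K=\{\xi\in\ell^2(G)^n:\xi d=0\}$. By \eqref{Tinv} it is invariant under $T$ and $T^{-1}$. We denote by $T_K$ the restriction of $T$ to $K$.
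\end{definition}

\begin{lemma}\label{cycles}
We have $\dim K=n-1$, $\Delta(T_K)=1$ and $\tau(\phi)=\log\Delta(I-T_K)$.
\end{lemma}

\begin{proof}
Since $F_n$ is not amenable, $d^*d=\sum_i(2-x_i-x_i^{-1})$ is invertible on $\ell^2(F_n)$ by Kesten's theorem \cite{Ke}, and hence also on $\ell^2(G)$. So $\xi\mapsto\xi d$ is onto and induces an isomorphism $\ell^2(G)^n/K\to\ell^2(G)$. This gives $\dim K=n-1$. By \eqref{Tinv}, this isomorphism conjugates the operator induced by $T$ to multiplication by $t$. Thus (D1), (D2) and (D4) give
$$\Delta(I-T)=\Delta(I-T_K)\,\Delta(1-t)=\Delta(I-T_K),\qquad\Delta(T)=\Delta(T_K).$$
The formula for $\tau(\phi)$ now follows from Theorem \ref{luck}.

Finally, write $\Phi$ as a product of Nielsen transformations. By the chain rule, $J(\Phi)$ is a product of elementary matrices, permutation matrices and diagonal matrices with entries in $\pm F_n$. Each of these has determinant $1$, so $\Delta(T)=1$.
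\end{proof}

\begin{definition}
The \emph{length} of $\phi$ is $L(\phi)=\min_\Phi\sum_{i=1}^n|\Phi(x_i)|$, where $\Phi$ ranges over the representatives of $\phi$. Note that $L(\phi)\geq2$.
\end{definition}

\begin{lemma}\label{HS}
We have $\|T_K\|_2^2\leq L(\phi)$ and $\|T_K^{-1}\|_2^2\leq L(\phi^{-1})$.
\end{lemma}

\begin{proof}
We claim that $T_K$ does not depend on the representative $\Phi$. Any other representative has the form $\Phi'(x)=g^{-1}\Phi(x)g$ with $g\in F_n$, and its stable letter in $G$ is $t'=tg$. Let $\nabla g$ be the row of Fox derivatives of $g$. The product rule gives
$$J(\Phi')=g^{-1}\big(J(\Phi)+\Phi(d)\,\nabla g\big),\qquad\text{so that}\qquad t'J(\Phi')=T+d\,t\,\nabla g.$$
The last summand vanishes on $K$, which proves the claim.

We may therefore assume that $\Phi$ realizes $L(\phi)$. The $i$-th row of $J(\Phi)$ is the $1$-chain of the geodesic from $1$ to $\Phi(x_i)$ in the Cayley tree. A geodesic does not repeat an edge, so this row has exactly $|\Phi(x_i)|$ non-zero coefficients, each equal to $\pm1$. Hence $\|T_K\|_2^2\leq\|T\|_2^2=L(\phi)$. By \eqref{Tinv}, the second inequality is the first one applied to $\Phi^{-1}$ and $t^{-1}$.
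\end{proof}

The next fact is well known, and we include its short proof.

\begin{lemma}\label{growth}
We have $\limsup_{k\to\infty}\frac1k\log L(\phi^k)\leq\log\lambda(\phi)$.
\end{lemma}

\begin{proof}
Let $g_i=\Phi^k(x_i)$, and let $R_k$ be the largest of the numbers $\|g_i\|$ and $\|g_ig_j\|$. The vertices of the Cayley tree that $g_i$ moves by at most $R_k$ span a subtree $Y_i$, which contains the axis of $g_i$.

Any two of these subtrees meet. This is clear if the axes of $g_i$ and $g_j$ meet. If the axes are at distance $D>0$, then $\|g_ig_j\|=\|g_i\|+\|g_j\|+2D$. The vertex of the first axis closest to the second is moved by $g_j$ a distance $\|g_j\|+2D\leq R_k$, so it lies in $Y_i\cap Y_j$.

By Helly's property all the $Y_i$ have a common vertex. Conjugating by it gives $L(\phi^k)\leq nR_k$. Finally, $\limsup R_k^{1/k}\leq\lambda(\phi)$ by the definition of the stretch factor.
\end{proof}

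\subsection{Proof of Theorem \ref{upper}}

For $u,v\geq0$ let $H(u,v)=uv/(u+v)$, with $H(0,0)=0$. This function is continuous, homogeneous of degree one and non-decreasing in each variable. The main estimate is:

\begin{proposition}\label{onestep}
For every $\phi\in\Out(F_n)$,
$$\tau(\phi)\leq n+\frac{n-1}2\,H\big(\log L(\phi),\log L(\phi^{-1})\big).$$
\end{proposition}

\begin{proof}
Let $\nu=\nu_{T_K}$ and $L_\pm=L(\phi^{\pm1})$. As $T_K$ is invertible, $\nu$ has compact support in $(0,\infty)$. Put $a=\nu((1,\infty))$ and $b=\nu((0,1))$. By Lemma \ref{cycles} we have $a+b\leq n-1$ and $\int\log s\,d\nu=0$. So we may define
$$P=\int_{s>1}\log s\,d\nu=\int_{s<1}\log(1/s)\,d\nu.$$

\textbf{Claim 1:} $\tau(\phi)\leq(n-1)\log2+P$.

\smallskip
\emph{Proof of Claim:} We have $(I-T_K)^*(I-T_K)\leq2(I+T_K^*T_K)$. By Lemma \ref{cycles} and (D3),
$$\tau(\phi)\leq\frac12\int\log(2+2s^2)\,d\nu\leq\int\log\big(2\max\{1,s\}\big)\,d\nu=(n-1)\log2+P.$$
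\hfill$\square$

\smallskip
\textbf{Claim 2:} $2(P-1)\leq a\log L_+$ and $2(P-1)\leq b\log L_-$.

\smallskip
\emph{Proof of Claim:} If $a=0$ or $b=0$, then $P=0$ and there is nothing to prove. Otherwise, Jensen's inequality and Lemma \ref{HS} give
$$2P=\int_{s>1}\log s^2\,d\nu\leq a\log\Big(\frac1a\int_{s>1}s^2\,d\nu\Big)\leq a\log L_+-a\log a.$$
Since $-a\log a\leq1/e$, the first inequality follows. The second one follows in the same way from $\int s^{-2}\,d\nu=\|T_K^{-1}\|_2^2\leq L_-$. \hfill$\square$

\smallskip
By Claim 2,
$$2(P-1)\Big(\frac1{\log L_+}+\frac1{\log L_-}\Big)\leq a+b\leq n-1.$$
That is, $P\leq1+\frac{n-1}2H(\log L_+,\log L_-)$. We conclude by Claim 1, because $(n-1)\log2+1\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Apply Proposition \ref{onestep} to $\phi^k$ and divide by $k$. By Theorem \ref{luck},
$$\tau(\phi)\leq\frac nk+\frac{n-1}2\,H\Big(\frac{\log L(\phi^k)}k,\frac{\log L(\phi^{-k})}k\Big).$$
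Now let $k\to\infty$, and use Lemma \ref{growth} for $\phi$ and for $\phi^{-1}$.
\end{proof}

\section{Sharpness of the bound}

To show that Theorem \ref{upper} is optimal we need a lower bound for a determinant. We obtain it by choosing the automorphism so that, for a suitable grading, the top-degree part of the relevant matrix involves a sum of many free elements.

\subsection{Two estimates for determinants}

The first estimate is a form of Jensen's inequality. Gradings and leading coefficients are used in a similar way in the theory of $\ell^2$-Alexander torsion \cite{DFL,Liu}.

\begin{lemma}\label{leading}
Let $\psi\colon\Gamma\to\Z$ be a homomorphism. Let $M=\sum_{j\leq m}M_j$ be a square matrix over $\C\Gamma$, where the entries of $M_j$ are supported on $\psi^{-1}(j)$. Then $\Delta(M)\geq\Delta(M_m)$.
\end{lemma}

\begin{proof}
Let $M(\zeta)=\sum_j\zeta^{m-j}M_j$. For $|\zeta|=1$, the map $g\mapsto\zeta^{-\psi(g)}g$ extends to a trace-preserving automorphism of the von Neumann algebra of $\Gamma$, and it takes $M$ to $\zeta^{-m}M(\zeta)$. So $\Delta(M(\zeta))=\Delta(M)$ on the unit circle. Since $M(0)=M_m$, the lemma follows from (D5).
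\end{proof}

The determinant in the second estimate was computed exactly by Ben Aribi \cite{BA}. A rough bound is enough for us.

\begin{lemma}\label{freesum}
Let $N\geq8$, and suppose that $g_1,\dots,g_{N-1}$ freely generate a free group. Then $S=1+g_1+\dots+g_{N-1}$ satisfies $\log\Delta(S)\geq\frac12\log N-2$.
\end{lemma}

\begin{proof}
By (D4) we may work in the group generated by the $g_i$. There, $\left(\begin{smallmatrix}0&S\\S^*&0\end{smallmatrix}\right)$ is the adjacency operator of the $N$-regular tree. By \cite{Ke}, its spectral measure at a vertex is the probability measure $\mu$ with density
$$\frac{N\sqrt{4(N-1)-s^2}}{2\pi(N^2-s^2)},\qquad s^2\leq4(N-1).$$
Hence $\log\Delta(S)=\int\log|s|\,d\mu$. The density is at most $N^{3/2}/(\pi(N-2)^2)\leq N^{-1/2}$. Among probability measures with density at most $N^{-1/2}$, the integral of $\log|s|$ is smallest for the uniform measure on $[-\sqrt N/2,\sqrt N/2]$. For that measure it equals $\frac12\log N-\log2-1$.
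\end{proof}

\subsection{Automorphisms with large torsion}

Fix $p,q\geq1$ and $n=p+q+1$, and write $y=x_{q+1}$ and $z=x_{q+2}$. Define the \emph{height} $\psi\colon F_n\to\Z$ by $\psi(x_i)=(-1)^{i-q-1}$, so that $\psi(y)=1$ and $\psi(z)=-1$.

\begin{definition}\label{examples}
Let $k\geq3$ and $N=2^k$. Let $u_1,\dots,u_N$ be the $N$ words that are products of $k$ factors, each equal to $yz$ or $zy$. Let $v$ be the word among $zy$, $y^2$, $z^3y$ whose height is $-\psi(x_1)-\psi(x_n)$. Put
$$s_i=y^4z^8y^4\,u_i\,yz\,u_i,\qquad w=w(y,z)=s_1s_2\cdots s_N\,v.$$
We let $\phi_k$ be the outer class of the automorphism
$$\Phi(x_i)=x_{i+1}\quad(i<n),\qquad\Phi(x_n)=x_1w.$$
\end{definition}

This is indeed an automorphism, with inverse
$$\Phi^{-1}(x_i)=x_{i-1}\quad(i>1),\qquad\Phi^{-1}(x_1)=x_n\,w(x_q,x_{q+1})^{-1}.$$
The word $w$ is positive, ends in $y$, and has length at most $(4k+18)N+4$. Each $s_i$ has height $0$, so the choice of $v$ gives $\psi\circ\Phi=-\psi$.

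\begin{lemma}\label{stretch}
We have $\lambda(\phi_k)\leq(|w|+1)^{1/p}$ and $\lambda(\phi_k^{-1})\leq(|w|+1)^{1/q}$.
\end{lemma}

\begin{proof}
Let $c=(|w|+1)^{1/p}$ and give $x_i$ length $c^i$. Then $\Phi(x_n)$ has length at most $(|w|+1)c^{q+2}=c^{n+1}$. So $\Phi$ stretches each generator, and hence each word, by a factor of at most $c$.

For the inverse, let $c=(|w|+1)^{1/q}$ and give $x_i$ length $c^{-i}$. Then $\Phi^{-1}(x_1)$ has length at most $(|w|+1)c^{-q}=1$. So $\Phi^{-1}$ stretches each generator by a factor of at most $c$.
\end{proof}

Let $g_i=s_1\cdots s_i$ for $0\leq i\leq N-1$, and let $S=\sum_{i=0}^{N-1}g_i$.

\begin{lemma}\label{free}
The elements $g_1,\dots,g_{N-1}$ freely generate a free group.
\end{lemma}

\begin{proof}
It suffices to prove the same for $s_1,\dots,s_{N-1}$. These are positive words, so nothing cancels in $s_is_j$ or in $s_i^{-1}s_j^{-1}$. The $u_i$ are distinct words of equal length. So, for $i\neq j$, cancellation in $s_i^{-1}s_j$ stops within the first copies of $u_i$ and $u_j$, and cancellation in $s_is_j^{-1}$ stops within the second copies. Thus, in a non-empty reduced product of the $s_i^{\pm1}$, the subword $(yz)^{\pm1}$ between the two copies survives in every factor. Such a product is therefore non-trivial.
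\end{proof}

We can now bound the torsion from below.

\begin{proposition}\label{lower}
We have $\tau(\phi_k)\geq\frac12\log N-2$.
\end{proposition}

\begin{proof}
Write $G=G_{\phi_k}$, $w_y=\partial w/\partial y$ and $w_z=\partial w/\partial z$.

\smallskip
\textbf{Claim 1:} $\tau(\phi_k)=\log\Delta_G(h)$, where $h=w_z+w_yt+x_1^{-1}(t^{q+1}-t^{-p})$.

\smallskip
\emph{Proof of Claim:} Let $e_1,\dots,e_n$ be the standard basis of row vectors. For $i<n$ the $i$-th row of $I-tJ(\Phi)$ is $e_i-te_{i+1}$, and the last row is
$$e_n-te_1-tx_1w_y\,e_{q+1}-tx_1w_z\,e_{q+2}.$$
By subtracting left multiples of the other rows, we can replace each $e_i$ in the last row by $t^{n-i}e_n$. The resulting matrix is triangular. Its diagonal entries are $1$, except for the last one, which is
$$1-t^n-tx_1\big(w_yt^p+w_zt^{p-1}\big)=-tx_1\,h\,t^{p-1}.$$
The claim follows from Theorem \ref{luck}, (D1) and (D2). \hfill$\square$

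\smallskip
Let $\Gamma=\langle F_n,t^2\rangle$, a subgroup of index two in $G$. Since $\psi\circ\Phi^2=\psi$, the height extends to a homomorphism $\psi\colon\Gamma\to\Z$ with $\psi(t^2)=0$. For $a\in\Z F_n$ write $a'=tat^{-1}$. This operation changes the sign of heights, and $z'=y$.

We have $\ell^2(G)=\ell^2(\Gamma)\oplus\ell^2(\Gamma)t$. In this decomposition, right multiplication by $h$ is a $2\times2$ matrix over $\Z\Gamma$, whose rows are the coordinates of $h$ and $th$ in the basis $1,t$. Let $M$ be this matrix multiplied on the right by $\diag(1,y)$. By (D1) and (D4) we have $\Delta_\Gamma(M)=\Delta_G(h)^2$. Explicitly,
$$M=\begin{pmatrix}w_z&w_yy\\ w_y'\,t^2&(w_zz)'\end{pmatrix}+E,$$
where $E$ comes from the summand $x_1^{-1}(t^{q+1}-t^{-p})$ and involves only elements of height at most $2$.

\smallskip
\textbf{Claim 2:} All elements occurring in $M$ have height at most $4$, and the part of height $4$ is
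$$M_4=\begin{pmatrix}A&0\\0&B'\end{pmatrix}\begin{pmatrix}1&1\\t^2&1\end{pmatrix},\qquad\text{where }A=Sy^4\text{ and }B=Sy^4z^8.$$

\emph{Proof of Claim:} Since $w$ is positive, $w_y$ is the sum of the prefixes of $w$ that are followed by $y$, and $w_yy$ is the sum of the prefixes that end in $y$. The same holds for $z$.

All prefixes of $w$ have height in $[-4,4]$. Those of height $4$ are the words $g_iy^4$. Each of them ends in $y$ and is followed by $z$, so both $w_z$ and $w_yy$ have $A$ as their part of height $4$. The prefixes of height $-4$ are the words $g_iy^4z^8$. Each of them ends in $z$ and is followed by $y$, so both $w_y$ and $w_zz$ have $B$ as their part of height $-4$. The claim follows, because $a\mapsto a'$ changes the sign of heights. \hfill$\square$

\smallskip
The second factor of $M_4$ has determinant $\Delta(1-t^2)=1$, and $\Delta(A)=\Delta(B')=\Delta(S)$. By Lemma \ref{leading},
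$$\Delta_G(h)^2=\Delta_\Gamma(M)\geq\Delta_\Gamma(M_4)=\Delta(S)^2.$$
We conclude by Claim 1 and Lemmas \ref{freesum} and \ref{free}.
\end{proof}

\subsection{Irreducibility and hyperbolicity}

We use the terminology of \cite{BH}. Let $f$ be the map of the rose with $n$ petals defined by $\Phi$. Since $\Phi$ is positive, $f$ is a train track map. The graph of its transition matrix has a cycle of length $n$ through all vertices, and cycles of lengths $p$ and $p+1$. So this matrix is primitive, and $f$ is irreducible and expanding. We need the following known criterion.

\begin{theorem*}[Pfaff, Bestvina--Handel, Brinkmann]
Let $\phi$ be represented by a train track map that has primitive transition matrix, connected local Whitehead graphs and no periodic Nielsen path. Then $\phi$ is fully irreducible \cite[Proposition 4.1]{Pf}. Moreover, $\phi$ has no non-trivial periodic conjugacy class \cite{BH}, so $G_\phi$ is word-hyperbolic \cite{Bri}.
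\end{theorem*}

\begin{proposition}\label{iwip}
If $q=1$, then $\phi_k$ is fully irreducible and $G_{\phi_k}$ is word-hyperbolic.
\end{proposition}

\begin{proof}
Here $y=x_2$ and $z=x_3$. The derivative $Df$ permutes the directions $x_1,\dots,x_n$ cyclically. Since $w$ ends in $x_2$, it also permutes $\bar x_2,\dots,\bar x_n$ cyclically, and it sends $\bar x_1$ to $\bar x_2$. So $\{\bar x_1,\bar x_n\}$ is the only non-degenerate illegal turn.

The path $f(x_n)$ takes the turns $\{\bar x_1,x_2\}$ and $\{\bar x_2,x_2\}$. As $n$ and $n-1$ are coprime, the iterates of the second turn include every $\{\bar x_i,x_j\}$ with $i\geq2$. Hence the local Whitehead graph is connected. By the criterion, it remains to show:

\smallskip
\textbf{Claim:} The map $f$ has no periodic Nielsen path.

\smallskip
\emph{Proof of Claim:} Otherwise some power $f^r$ has an indivisible Nielsen path. By \cite[Section 3]{BH} it has the form $\alpha\bar\beta$, where $\alpha$ and $\beta$ are non-trivial legal paths that meet in an illegal turn, and $f^r(\alpha)=\alpha\gamma$, $f^r(\beta)=\beta\gamma$ for some path $\gamma$. We read these paths as words, counting a partial initial edge as a letter. We may assume that $\alpha$ ends in $x_n$ and $\beta$ ends in $x_1$.

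Because $f$ is expanding, each of $\alpha$ and $\beta$ lies in an iterated image of its own first edge. So both are positive words. In the $f$-image of a positive word, every $x_1$ is followed by $w$. In particular, there is a copy of $w$ between any two occurrences of $x_1$ in $\beta$.

Let $\delta$ be the longest common suffix of the paths $f(\alpha)$ and $f(\beta)$. The path obtained by tightening $f(\alpha\bar\beta)$ is again a periodic Nielsen path, so it is not legal. Therefore the two letters that precede $\delta$ are $x_1$ and $x_n$. Since $x_1$ is followed by $w$, we get $|\delta|\geq|w|$. Now $f(\alpha)$ ends in $w$, so $f(\beta)$ ends in $w$ as well.

Write $\beta=\beta_0x_2^jx_1$ with $j\geq0$ maximal, so that $f(\beta)=f(\beta_0)z^jy$. The word $w$ contains $yy$, so it is not a suffix of $z^jy$. Hence $\beta_0$ is non-empty and $f(\beta_0)$ ends in $y$ or $z$. The last letter of $\beta_0$ is then $x_1$, $x_2$ or $x_n$. It is not $x_2$ by the choice of $j$, and it is not $x_1$ because $x_2^j$ contains no copy of $w$. So it is $x_n$, and $w$ is a suffix of $wz^jy$. This forces $w$ to be a suffix of a power of $z^jy$, which is impossible because $w$ contains both $yy$ and $z$.
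\end{proof}

We can now prove:

\begin{repsharp}
Let $p,q\geq1$ and $n=p+q+1$. There are $\phi_k\in\Out(F_n)$, with irreducible train track representatives, such that as $k\to\infty$
$$\tau(\phi_k)\sim\frac{k\log2}{2},\qquad \log\lambda(\phi_k)\sim\frac{k\log2}{p},\qquad\log\lambda(\phi_k^{-1})\sim\frac{k\log2}{q}.$$
In particular, the ratio of the two sides in Theorem \ref{upper} tends to $1$. If $q=1$, then $\phi_k$ is fully irreducible and $G_{\phi_k}$ is word-hyperbolic.
\end{repsharp}

\begin{proof}
Take $\phi_k$ from Definition \ref{examples}. Put $\ell_k=\log(|w|+1)$, $a_k=\log\lambda(\phi_k)$ and $b_k=\log\lambda(\phi_k^{-1})$. Then $\ell_k=k\log2+O(\log k)$. By Proposition \ref{lower}, Theorem \ref{upper} and Lemma \ref{stretch},
$$\frac{k\log2}2-2\leq\tau(\phi_k)\leq\frac{p+q}2H(a_k,b_k)\leq\frac{p+q}2H\Big(\frac{\ell_k}p,\frac{\ell_k}q\Big)=\frac{\ell_k}2.$$
So all terms in this chain are asymptotic to $\frac12k\log2$. In particular $\ell_k/a_k+\ell_k/b_k\to p+q$. Since $\ell_k/a_k\geq p$ and $\ell_k/b_k\geq q$, these two ratios tend to $p$ and $q$ respectively. The last assertion is Proposition \ref{iwip}.
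\end{proof}

\begin{proof}[Proof of Corollary \ref{best}]
The two inequalities follow from Theorem \ref{upper}, because $H(u,v)\leq u$ and $H(u,v)\leq(u+v)/4$. For $q=1$, Theorem \ref{sharp} gives
$$\frac{\tau(\phi_k)}{(n-1)\log\lambda(\phi_k)}\longrightarrow\frac{n-2}{2(n-1)},$$
and this limit tends to $\frac12$ as $n\to\infty$. For $p=q=1$ it gives
$$\frac{\tau(\phi_k)}{(n-1)\log\big(\lambda(\phi_k)\lambda(\phi_k^{-1})\big)}\longrightarrow\frac18.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{brock}]
Take $q=1$. The automorphism $\Phi$ sends $\langle x_1,\dots,x_{n-1}\rangle$ to $\langle x_2,\dots,x_n\rangle$. These two free factors determine one-edge free splittings. Both splittings are collapses of the rose, so they are adjacent in the free splitting graph. Hence $\phi_k$ has translation length at most $1$, while $\tau(\phi_k)\to\infty$ by Theorem \ref{sharp}.
\end{proof}

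Theorem \ref{upper} is optimal in each rank $n\geq3$, but we have shown \eqref{KMfree} to be optimal only as the rank grows. In a fixed rank, our results place the supremum of $\tau(\phi)/\log\lambda(\phi)$ between $(n-2)/2$ and $(n-1)/2$.

\begin{question}
Is $\tau(\phi)\leq\frac12(n-2)\log\lambda(\phi)$ for all $n\geq3$ and all $\phi\in\Out(F_n)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BA} F. Ben Aribi, \emph{Fuglede--Kadison determinants over free groups and Lehmer's constants}, Confluentes Math. 14 (2022).

\bibitem{BH} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. 135 (1992), 1--51.

\bibitem{Bri} P. Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. 10 (2000), 1071--1089.

\bibitem{Br} J. Brock, \emph{Weil--Petersson translation distance and volumes of mapping tori}, Comm. Anal. Geom. 11 (2003), 987--999.

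\bibitem{BB} J. Brock and K. Bromberg, \emph{Inflexibility, Weil--Petersson distance, and volumes of fibered 3-manifolds}, Math. Res. Lett. 23 (2016), 649--674.

\bibitem{Bro} L. G. Brown, \emph{Lidskii's theorem in the type II case}, in Geometric methods in operator algebras (Kyoto, 1983), Pitman Res. Notes Math. Ser. 123, 1986, 1--35.

\bibitem{Cl1} M. Clay, \emph{$\ell^2$-torsion of free-by-cyclic groups}, Q. J. Math. 68 (2017); arXiv:1509.09258.

\bibitem{Cl2} M. Clay, \emph{Chain flaring and $L^2$-torsion of free-by-cyclic groups}, arXiv:2107.09775.

\bibitem{DFL} J. Dubois, S. Friedl and W. L\"uck, \emph{The $L^2$-Alexander torsion of 3-manifolds}, J. Topol. 9 (2016), 889--926.

\bibitem{Fox} R. H. Fox, \emph{Free differential calculus. I}, Ann. of Math. 57 (1953), 547--560.

\bibitem{FK} B. Fuglede and R. V. Kadison, \emph{Determinant theory in finite factors}, Ann. of Math. 55 (1952), 520--530.

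\bibitem{HM} M. Handel and L. Mosher, \emph{The expansion factors of an outer automorphism and its inverse}, Trans. Amer. Math. Soc. 359 (2007), 3185--3208.

\bibitem{Ke} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959), 336--354.

\bibitem{KM} S. Kojima and G. McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. 22 (2018), 2403--2426.

\bibitem{Liu} Y. Liu, \emph{Degree of $L^2$-Alexander torsion for 3-manifolds}, Invent. Math. 207 (2017), 981--1030.

\bibitem{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{LS} W. L\"uck and T. Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999), 518--567.

\bibitem{Pf} C. Pfaff, \emph{Ideal Whitehead graphs in $\Out(F_r)$ II: the complete graph in each rank}, J. Homotopy Relat. Struct. 10 (2015), 275--301.

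\end{thebibliography}

\end{document}
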